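# Infinite-time bubbling at arbitrary polynomial rates for the energy-critical Schrödinger equation in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ortoleva and Perelman constructed solutions of the focusing quintic NLS in $\mathbb R^3$ that follow a ground state with scale $t^\nu$ and phase $\alpha_0\log t$, for small $\nu$ and $\alpha_0$. They suggested that all $\nu>-1/2$ and all $\alpha_0\in\mathbb R$ should occur. We prove this and show that the range is sharp. More generally, we realize every scale $\lambda(t)\gtrsim t^{-1/2+\delta}$ and every phase $\alpha(t)$ for which $t\lambda'/\lambda$ and $t\alpha'$ are bounded.

## 1. Introduction

Consider
$$i\psi_t+\Delta\psi+|\psi|^4\psi=0,\qquad x\in\mathbb R^3.\tag{1.1}$$
Let $W=(1+|x|^2/3)^{-1/2}$ and $W_\lambda=\lambda^{1/2}W(\lambda\,\cdot)$. Let $X$ be the space of radial functions in $\dot H^1\cap\dot H^2$. We ask for which functions $\lambda,\alpha$ there is a solution with
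$$\psi(t)-e^{i\alpha(t)}W_{\lambda(t)}-e^{it\Delta}\zeta^*\longrightarrow0\qquad(t\to+\infty).\tag{1.2}$$

### Previous results

Ortoleva and Perelman [OP, Theorem 1.1] obtained (1.2) in $X$, with $\zeta^*$ arbitrarily small, for $\lambda=t^\nu$ and $\alpha=\alpha_0\log t$ with $|\nu|+|\alpha_0|$ sufficiently small. Their Remark 1.3 suggests that the result should extend to all $\nu>-1/2$ and $\alpha_0\in\mathbb R$. To my knowledge, theirs remains the best result on infinite-time rates for (1.1); see the recent overview in [K].

The later constructions of Schmid [S] (a continuum of rates) and Kim [K] (quantized rates for smooth data) concern finite-time blow-up. For the quintic wave equation in $\mathbb R^3$, Donninger and Krieger [DK] obtained small powers of $t$. Pillai [Pi] obtained a symbol class of scales, including oscillating ones, also under smallness conditions.

### New results

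**Theorem 1.** Let $\lambda:[1,\infty)\to(0,\infty)$ and $\alpha:[1,\infty)\to\mathbb R$ be $C^1$. Suppose that for some $M,c,\delta>0$,
$$\frac{t|\lambda'(t)|}{\lambda(t)}+t|\alpha'(t)|\le M,\qquad \lambda(t)\ge c\,t^{-1/2+\delta}.\tag{H}$$
Then for every $\eta_0>0$ there are a solution $\psi\in C([t_0,\infty);X)$ of (1.1) and $\zeta^*\in X$ with $\|\zeta^*\|_X\le\eta_0$ such that (1.2) holds in $\dot H^1$. The convergence holds in $X$ if $\lambda,\alpha$ are replaced by suitable smooth functions $\tilde\lambda=(1+o(1))\lambda$ and $\tilde\alpha=\alpha+o(1)$.

**Theorem 2.**

(a) Let $\lambda=t^\nu$ and $\alpha=\alpha_0\log t$, with any $\nu>-1/2$ and any $\alpha_0\in\mathbb R$. Then $\psi$ in Theorem 1 can be chosen so that (1.2) holds in $X$ with exactly these parameters.

(b) Suppose a solution $\psi\in C([t_0,\infty);\dot H^1)$ satisfies (1.2) in $\dot H^1$ for some $\zeta^*\in\dot H^1$ and any functions $\lambda,\alpha$. Then $t^{1/2}\lambda(t)\to\infty$.

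Thus **the rate $t^\nu$ occurs if and only if $\nu>-1/2$.**

Hypothesis (H) involves no smallness, no monotonicity and no higher derivatives. For large $t$ it allows $\lambda=t^\nu(\log t)^a$ with $\nu>-1/2$, and $\lambda=2+\sin\log t$. It also allows
$$\lambda(t)=t^{\,a+b\sin\log\log t},\qquad a-|b|>-1/2 .$$
So a single solution can alternate forever between spreading almost at the self-similar rate and concentrating at an arbitrarily high polynomial rate.

The theorem of [OP] also contains pointwise bounds on $\zeta=\psi-e^{i\alpha}W_\lambda$ and additional regularity of $\zeta^*$. These refinements are not claimed here. For $\nu>2$, their bound $\|\zeta\|_{L^\infty}\lesssim t^{-(1+\nu)/2}$ would force $\zeta^*=0$. To see this, test against $e^{it\Delta}\varphi$ with $\hat\varphi\in C_c^\infty(\mathbb R^3\setminus0)$, whose $L^1$ norm is $O(t^{3/2})$.

### Method

Outside the bubble, $r\psi$ is close to an even solution $w$ of the one-dimensional free equation, with $w(0,t)\approx\sqrt{3/\lambda}\,e^{i\alpha}$. For power laws this matching is implicit in [OP]; see [DMW] for a parabolic analogue. We construct a free wave whose trace is asymptotic to the prescribed function. We then alternate inner and outer corrections, following an idea of Krieger, Schlag and Tataru [KST].

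The main new tool is Proposition 6, which inverts the free operator in spaces with arbitrary polynomially varying weights. It replaces explicit matched expansions and gives an error $O(t^{-n})$ for any $n$. As in [BW, Pe, S], this accuracy compensates for the polynomial growth of the linearized flow. The only nonstandard result used without proof is Proposition 12, taken from [OP].

## 2. Notation

We may assume $\delta\le1/4$. Put
$$A=\sqrt{3/\lambda},\qquad p=Ae^{i\alpha},\qquad \ell=1/\lambda,\qquad \varepsilon=\ell/\sqrt t,\qquad \varrho=r+\ell .$$
Then
$$A^4=9\ell^2,\qquad \varepsilon\lesssim t^{-\delta},\qquad A\lesssim t^{1/4-\delta/2}.\tag{2.1}$$
Except in Lemmas 3–5, statements hold for $t\ge t_0$, and $t_0$ is increased finitely many times. The symbol $C_0$ denotes constants depending only on $M$. Fix a smooth even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

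For $v=r\psi$, equation (1.1) becomes
$$Lv+N(v)=0,\quad v(0,t)=0,\qquad L=i\partial_t+\partial_r^2,\quad N(v)=r^{-4}|v|^4v .$$
If $v(0)=0$, then $\|v/r\|_X\sim\|v_r\|_{H^1(\mathbb R_+)}$. The ground states are
$$Q_q(r)=\frac{q\,r}{\sqrt{r^2+|q|^4/3}}=r\,\frac q{|q|}\,W_{3/|q|^2}(r),\qquad q\in\mathbb C\setminus\{0\}.$$
For $|q|\sim A$, with $D_q$ the real derivative,
$$|(r\partial_r)^lD_q^nQ_q|\lesssim A^{1-n}\frac r\varrho,\qquad |(r\partial_r)^lD_q^n(Q_q-q)|\lesssim A^{1-n}\frac{\ell^2}{\varrho^2}.\tag{2.2}$$

Set
$$y=\frac r{\sqrt t},\qquad t_+=t+r^2,\qquad t_-=\frac{t^2}{t_+}=\Big(\frac1t+\frac{r^2}{t^2}\Big)^{-1},\qquad\vartheta=\max(1,t_-).$$
The *near region* is $|y|\le2$, where $t_\pm\sim\vartheta\sim t$. The *far region* is $|y|\ge1$, where $t_+\sim r^2$.

Let $S=2t\partial_t+r\partial_r$, so that $LS=(S+2)L$. Throughout,
$$\Gamma=S^k\partial_t^j,\qquad k\ge0,\quad j\in\{0,1\}.$$
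We write $f\in\mathcal O(m)$ if every $\Gamma f$ is continuous and
$$|\Gamma f|\le C_{k,\eta}\,t_+^\eta\,\vartheta^{-j}\,m\qquad\text{for all }\eta>0.$$
For functions of $t$ alone, take $r=0$ in this definition. These classes are stable under $S$, conjugation and multiplication by $\chi(y)$, and $\mathcal O(m)\mathcal O(m')\subset\mathcal O(mm')$.

A positive function $\mu$ on $[1,\infty)$ is *tempered* if $s\mapsto\log\mu(e^s)$ is Lipschitz. By (H), $A$ and $\varepsilon$ are tempered. Define
$$\mu^*(r,t)=\max_{\vartheta\le\sigma\le t_+}\mu(\sigma).$$
Then $\mu^*\ge\mu(t)$ everywhere, and $\mu^*\sim\mu(t)$ in the near region.

## 3. The free equation on the line

### 3.1. Oscillatory integrals

The *free wave with amplitude* $a$ is $u=\int e^{i(r\xi-t\xi^2)}a(\xi)\,d\xi$. Then $\Gamma u$ is the free wave with amplitude $(-1-\xi\partial_\xi)^k[(-i\xi^2)^ja]$.

**Lemma 3.** Let $a\in\mathcal S(\mathbb R)$, $t>0$, and $n,K\ge1$.

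(a) If $a$ is supported in $|\xi|\ge\Xi$ and $|r|\le t\Xi$, then
$$|u|\le C_n\,\Xi\,(t\Xi^2)^{-n}\max_{l\le n}\|(\xi\partial_\xi)^la\|_\infty .$$

(b) If $a$ vanishes to infinite order at $0$, then $|\Gamma u|\lesssim\min(1,t_-^{-n})$. The constant is controlled by a Schwartz seminorm of $a$.

(c) If $\partial_r^lu(0,0)=0$ for $l\le2K+1$, then $|\Gamma u|\lesssim t_+^K$ for $t_+\le1$. The constant is controlled by finitely many derivatives of $u$ on $[-|r|,|r|]\times[0,t]$.

*Proof.* (a) On the support, $|\xi\partial_\xi(r\xi-t\xi^2)|\ge t\xi^2$, and all $\xi\partial_\xi$-derivatives of the phase are $O(t\xi^2)$. Integrate by parts $n$ times.

(b) It suffices to treat $\Gamma=1$ and $t_-\ge1$. Split $a$ with $\chi(\xi/\Xi)$, where $\Xi=t_-^{-1/4}\ge|r|/t$. The low part is $O(\Xi^{l})$ for every $l$. For the high part use (a) and $t\Xi^2\ge t_-^{1/2}$.

(c) By the equation, $\partial_r^l\partial_t^{l'}u(0,0)=0$ for $l+2l'\le2K+1$. Apply Taylor's formula to $\Gamma u$. ∎

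Define the forward and backward solutions of $Lw=F$ by
$$E^+F=-i\int_{-\infty}^te^{i(t-s)\partial_r^2}F(s)\,ds,\qquad E^-F=i\int_t^\infty e^{i(t-s)\partial_r^2}F(s)\,ds .$$
For compactly supported $F$, scaling and time translation give
$$\Gamma E^\pm F=E^\pm\big((S+2)^k\partial_t^jF\big).\tag{3.1}$$

**Lemma 4.** Let $F$ have compact support in $\mathbb R\times(0,\infty)$, with all $S^kF$ continuous. Write $s_-=s^2/(s+r'^2)$. Then for all $n$ and $t>0$,
$$|E^-F(r,t)|\le C_n\int_t^\infty\!\!\int_{\mathbb R}(s-t)^{-1/2}\min\Big(1,\frac{s_-}{t_-}\Big)^n\sum_{k\le n}|S^kF(r',s)|\,dr'ds .$$

*Proof.* Let $S$ act in $(r',s)$. The kernel is a constant times $(s-t)^{-1/2}e^{i\phi}$, where
$$\phi=-\frac{(r'-r)^2}{4(s-t)},\qquad S\phi=\frac{(r'-r)(tr'-sr)}{2(s-t)^2}.$$
Split the integral using $\theta=\chi(r'\sqrt{t_-}/(2s))$. On the support of $\theta$ we have $1/s_-\le17/t_-$, so the trivial bound suffices.

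On the support of $1-\theta$ we have $|r'|/s\ge2t_-^{-1/2}\ge2|r|/t$. Hence
$$|r'-r|\sim|r'|,\qquad|tr'-sr|\sim t|r'|,\qquad s_-\sim s^2/r'^2\le t_- .$$
The functions $(1-\theta)(s-t)^{-1/2}$ and $1/S\phi$ are $O((s-t)^{-1/2})$ and $O((s-t)^2/(tr'^2))$, respectively. Each application of $S$ multiplies these bounds by at most $Cs/(s-t)$. So each integration by parts with $S$ gains a factor $s(s-t)/(tr'^2)\lesssim s_-/t_-$. The boundary terms at $s=t$ contain positive powers of $s-t$ and vanish. ∎

### 3.2. A weighted right inverse

The next lemma propagates low frequencies backward and high frequencies forward in time. The resulting solution is small near $r=0$ both long before and long after the source acts.

**Lemma 5.** Fix $K\ge1$. Let $Y\in\{1,2,4,\dots\}$ and $B\ge1$. Let $F$ be even in $r$ and supported in $\{1/2\le t\le2,\ |r|\le3Y\}$. If $Y>1$, assume also that $F=0$ for $|r|<Y/3$. Suppose $|\Gamma F|\le C_kB^j$ for all $\Gamma$, these derivatives being continuous.

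Then $Lw=F$ has an even solution on $t>0$, depending linearly on $F$, such that
$$|\Gamma w|\lesssim B^j\,Y\min\Big(1,\frac{t_+}{Y^2},\frac1{Y^2t_-}\Big)^K,\tag{3.2}$$
$$w\in C_tH^2,\qquad\|\partial_r^lw(t)\|_{L^2}\lesssim Y^{1/2}B^{l/2}\quad(l=0,1,2).\tag{3.3}$$
Each constant depends on finitely many $C_k$ and not on $Y$ or $B$. Property (3.3) also holds for $E^-F$.

*Proof.* Write $O(Y^{-\infty})$ for a quantity that is $O(Y^{-n})$ for every $n$.

*Construction.* The function $G=E^+F-E^-F$ is the free wave with amplitude
$$a_F(\xi)=\frac1{2\pi i}\iint e^{i(s\xi^2-r'\xi)}F(r',s)\,dr'ds .$$
On this exponential, $\xi\partial_\xi$ acts as $S$. Also $-i\xi^2a_F=a_{\partial_tF}$. Therefore
$$|(\xi\partial_\xi)^l(\xi^{2j}a_F)|\lesssim B^jY.\tag{3.4}$$
The $S$-derivative of the phase is $\xi(2s\xi-r')$. Its size is comparable to $\xi^2$ for $|\xi|\ge6Y$, and to $Y|\xi|$ for $1\le|\xi|\le Y/50$. Higher $S$-derivatives obey the same upper bounds. Integration by parts gives $a_F\in\mathcal S$ and
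$$(\xi\partial_\xi)^la_F=O(Y^{-\infty})\qquad\text{for }1\le|\xi|\le Y/50.\tag{3.5}$$

Let $G_{\rm lo}$ be the free wave with amplitude $\chi a_F$. The convolution kernel of the multiplier $\chi(\xi)e^{-i(t-s)\xi^2}$ is Schwartz, uniformly for bounded $t-s$. By the support of $F$,
$$\text{every derivative of }G_{\rm lo}\text{ is }O(Y^{-\infty})\text{ on }\{|r|\le Y/6,\ 0\le t\le1/2\}.\tag{3.6}$$
Fix even $\phi_0,\dots,\phi_K\in\mathcal S$ with Fourier support in $1<|\xi|<2$ and $\phi_l^{(2n)}(0)=\delta_{ln}$ for $0\le l,n\le K$. They exist because the functions $\xi^{2n}$ are linearly independent on $(1,2)$. Define
$$G_0=\sum_{l=0}^K\partial_r^{2l}G_{\rm lo}(0,0)\,e^{it\partial_r^2}\phi_l,\qquad w=E^+F-G_{\rm lo}+G_0 .$$
The coefficients of $G_0$ are $O(Y^{-\infty})$ by (3.6).

*Global bounds.* The dispersive estimate, (3.1) and (3.4) give $|\Gamma w|\lesssim B^jY$ everywhere. Unitarity gives $\|\partial_t^jw\|_{L^2}\lesssim B^jY^{1/2}$, with continuity in time. Now (3.3) follows from $w_{rr}=F-iw_t$ and interpolation. The same argument applies to $E^-F$.

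*Times $t\le1/2$.* Here $t_+\le1/t_-$, so the third entry of the minimum in (3.2) can be dropped. For $|r|\ge Y/6$ the global bound suffices. For $|r|\le Y/6$ we use $w=G_0-G_{\rm lo}$. The $r$-derivatives of this free wave vanish at $(0,0)$ through order $2K+1$. So (3.6) and Lemma 3(c) give $|\Gamma w|\le O(Y^{-\infty})\min(1,t_+)^K$.

*Times $t\ge1/2$.* Here $t_+\ge1/(4t_-)$, so the second entry can be dropped. Let $\Xi=\max(1,Y/100)$. For $|r|\ge t\Xi$ we have $Y^2t_-\lesssim1$, and the global bound suffices.

For $|r|\le t\Xi$, write $w=E^-F+(G_0+G_{\rm mid})+G_{\rm hi}$. Here $G_{\rm mid}$ and $G_{\rm hi}$ have amplitudes $(\chi(\xi/\Xi)-\chi(\xi))a_F$ and $(1-\chi(\xi/\Xi))a_F$.

- Since $s_-\sim Y^{-2}$ on the support of $F$, Lemma 4 gives $|\Gamma E^-F|\lesssim B^jY(Y^2t_-)^{-K}$.
- By (3.5), the amplitude of $G_0+G_{\rm mid}$ is $O(Y^{-\infty})$ in $\mathcal S$, and it vanishes for $|\xi|<1$. Lemma 3(b) gives the bound $O(Y^{-\infty})t_-^{-K}$.
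- By (3.4) and Lemma 3(a), $|\Gamma G_{\rm hi}|\lesssim B^jY\Xi(t\Xi^2)^{-K-1}\lesssim B^jY(Y^2t_-)^{-K}$.

This proves (3.2). ∎

Call $w$ *radiative* if $w_r\in C([t_0,\infty);H^1(\mathbb R))$ and $e^{-it\partial_r^2}w_r(t)$ converges in $H^1$ as $t\to\infty$. The limit is its *scattering datum*. We use two types of weights:

- **Type I:** $m=\mu^*$, with $\mu$ tempered and $\mu\lesssim A$.
- **Type II:** $m=\vartheta^{-J}t^{-\gamma}$, with $J\in\mathbb N$ and $\gamma>0$.

In both cases the function $\mu(t)=m(0,t)$ is tempered, and $\mu\le m\le\mu^*\lesssim t_+^{1/4-\delta/2}$.

**Proposition 6.** Let $m$ be of type I or II, and let $F\in\mathcal O(m/t_+)$ be even in $r$. Then, for large $t$, the equation $Lw=F$ has an even radiative solution $w\in\mathcal O(m)$. It satisfies $w_{rr}\in\mathcal O(\mu/t)$ in the near region. Its scattering datum can be made arbitrarily small.

*Proof.* Decompose $F$ into pieces $F_{T,Y}$ using the cutoffs $\chi(t/T)-\chi(2t/T)$ and $\chi(y/Y)-\chi(2y/Y)$. For $Y=1$, replace the second cutoff by $\chi(y)$. Here $T\ge T_0$ and $Y\ge1$ are dyadic, and $T_0$ is large. The pieces sum to $F$ for $t\ge T_0$.

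Put $\sigma_+=TY^2$ and $\sigma_-=\max(1,T/Y^2)$. On the support of $F_{T,Y}$ we have $t_+\sim\sigma_+$, $\vartheta\sim\sigma_-$ and $m\sim m_{T,Y}$, where
$$m_{T,Y}=\max_{[\sigma_-,\sigma_+]}\mu\quad\text{(type I)},\qquad m_{T,Y}=\sigma_-^{-J}T^{-\gamma}\quad\text{(type II)}.$$
The function $TF_{T,Y}(\sqrt T\,r,Tt)$, divided by $\sigma_+^\eta Y^{-2}m_{T,Y}$, satisfies the hypotheses of Lemma 5 uniformly, with $B=T/\sigma_-=\min(T,Y^2)$.

*Type I.* Let $K_0$ be an integer Lipschitz constant for $\log\mu(e^s)$. Apply Lemma 5 with $K=K_0+3$ and undo the scaling to obtain $w_{T,Y}$. Set
$$Z=\max\big(1,\ TY^2/t_+,\ Y^2t_-/T\big).$$
Then $\sigma_+\le Zt_+$ and $\vartheta\le Z\sigma_-$, so $m_{T,Y}\le Z^{K_0}m(r,t)$. For $\eta\le1$, (3.2) gives
$$|\Gamma w_{T,Y}|\lesssim\sigma_+^\eta\sigma_-^{-j}m_{T,Y}Y^{-1}Z^{-K}\le t_+^\eta\vartheta^{-j}m\,Y^{-1}\min(1,t_+/T).$$
Summing over $Y$ and $T$ costs a factor $\log(2t_+)$. Hence $w=\sum w_{T,Y}\in\mathcal O(m)$.

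*Type II.* Take $w_{T,Y}=E^-F_{T,Y}$ and $w=\sum w_{T,Y}$. Note that $\min(1,s_-/t_-)\le\vartheta(r',s)/\vartheta(r,t)$. For small $\eta$, Lemma 4 and (3.1) give
$$|\Gamma w|\lesssim\vartheta^{-J-j}\int_t^\infty\!\!\int_{\mathbb R}\frac{s^{-\gamma}(s+r'^2)^{\eta-1}}{(s-t)^{1/2}}\,dr'ds\lesssim\vartheta^{-J-j}t^{\eta-\gamma}.$$

*Scattering.* For $l=1,2$ we have $(B/T)^{l/2}\le YT^{-1/2}$. In both cases (3.3) therefore yields
$$\sup_t\|\partial_rw_{T,Y}\|_{H^1}\lesssim\sigma_+^{\eta-1/4}m_{T,Y}\lesssim(TY^2)^{\eta-\delta/2}.$$
For $\eta<\delta/2$ the sum converges, and it tends to $0$ as $T_0\to\infty$. Each $w_{T,Y}$ is a free wave for $t\ge2T$. So $w$ is radiative, with a scattering datum as small as desired.

*Near region.* The even function $u=\Gamma w$ satisfies
$$\partial_r\big(e^{-ir^2/4t}u_r\big)=e^{-ir^2/4t}\Big((S+2)^k\partial_t^jF-\frac i{2t}Su\Big).\tag{3.7}$$
The right side is continuous and $O(t^{\eta-j-1}\mu)$ for $|y|\le2$. Integrating from $r=0$, where $u_r=0$, gives $|u_r|/|r|+|u_{rr}|\lesssim t^{\eta-j-1}\mu$. ∎

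### 3.3. A free wave with prescribed trace

**Lemma 7.** There is an even radiative solution $w_0\in\mathcal O(A^*)$ of $Lw_0=0$, with arbitrarily small scattering datum and with $\partial_r^2w_0\in\mathcal O(A/t)$ in the near region. Its trace $q_0(t)=w_0(0,t)$ satisfies
$$q_0/p\to1,\qquad t|q_0'|\le C_0A .$$
If $\lambda=t^\nu$ and $\alpha=\alpha_0\log t$, one can arrange $q_0-p=O(t^{-n})$ for all $n$.

*Proof.* For $\beta\ge1$ let $k_\beta(s)=\sqrt{\beta/\pi}\,e^{-\beta s^2}$. The function $k_\beta(\log t)$, with $-\pi\le\arg t\le0$, is holomorphic in the lower half-plane. It decays faster than any power at $0$ and at $\infty$. Its restriction to $\mathbb R$ is Schwartz, vanishes to infinite order at $0$, and has all seminorms $O(e^{10\beta})$, since $\pi^2<10$. By the Paley–Wiener theorem,
$$k_\beta(\log t)=\int_0^\infty e^{-iEt}a_\beta(E)\,dE,\qquad a_\beta\in\mathcal S(\mathbb R),\quad\operatorname{supp}a_\beta\subset[0,\infty).$$

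Let $\Omega_\beta$ be the free wave with amplitude $|\xi|a_\beta(\xi^2)$. This amplitude is even, Schwartz, and vanishes to infinite order at $0$. We have $\Omega_\beta(0,t)=k_\beta(\log t)$. By evenness and the equation, all derivatives of $\Omega_\beta$ vanish at $(0,0)$. Lemma 3 gives, for every $K$,
$$|\Gamma\Omega_\beta|\lesssim e^{10\beta}\min(1,t_+,1/t_-)^K .$$

With $\beta(s)=\sqrt{1+s}$ and $\sigma_0$ large, define
$$w_0(r,t)=\int_{\sigma_0}^\infty p(\sigma)\,\Omega_{\beta(\log\sigma)}\Big(\frac r{\sqrt\sigma},\frac t\sigma\Big)\frac{d\sigma}\sigma .$$
Since $e^{10\beta(\log\sigma)}\lesssim\sigma^\eta$ and $A$ is tempered, taking $K$ large gives
$$|\Gamma w_0|\lesssim\int_1^\infty A(\sigma)\sigma^{\eta-j}\min\Big(1,\frac{t_+}\sigma,\frac\sigma{t_-}\Big)^K\frac{d\sigma}\sigma\lesssim t_+^{2\eta}\vartheta^{-j}A^* .$$
Also $\|\partial_rw_0\|_{H^1}\lesssim\int_{\sigma_0}^\infty A(\sigma)\sigma^{\eta-1/4}\,d\sigma/\sigma$, which is small by (2.1). The near-region bound follows from (3.7) with $F=0$.

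For the trace, put $s=\log t$ and $\tilde p(s)=p(e^s)$. Then
$$(t\partial_t)^lq_0=\int_{\log\sigma_0}^\infty\tilde p(s')\,k^{(l)}_{\beta(s')}(s-s')\,ds',\qquad l=0,1 .$$
With $u=s-s'$, we have
$$|\tilde p(s')-\tilde p(s)|\le C_0A(t)|u|e^{C_0|u|},\qquad|\beta(s')-\beta(s)|\le\frac{|u|}{\beta(s)},\qquad|\partial_\beta k_\beta^{(l)}(u)|\lesssim e^{-u^2/2}.$$
So replacing $\beta(s')$ by $\beta=\beta(s)$ changes both integrals by $O(A/\beta)$. Next, replacing $\tilde p(s')$ by $\tilde p(s)$ changes them by at most
$$C_0A\int|u|e^{C_0|u|}|k_\beta^{(l)}(u)|\,du\le C_0A\beta^{(l-1)/2}.$$
What remains is $p(t)(1+o(1))$ for $l=0$ and $o(A)$ for $l=1$. Since $\beta(s)\to\infty$, both claims about $q_0$ follow.

For power laws, $p=\sqrt3\,t^\varkappa$ with $\varkappa=-\nu/2+i\alpha_0$. In this case take $\beta\equiv1$ and multiply $w_0$ by $e^{-\varkappa^2/4}$. The claims follow from $\int_{\mathbb R}e^{\varkappa s'}k_1(s-s')\,ds'=e^{\varkappa s+\varkappa^2/4}$. ∎

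## 4. Approximate solutions of arbitrary order

We seek $v=Q_{q(t)}+g$ on $r\ge0$. Call $(q,g)$ *admissible* if the following hold.

- **(A1)** $q-q_0\in\mathcal O(A\varepsilon)$.
- **(A2)** $g$ is $C^2$ in $r$, $g(0,t)=g_r(0,t)=0$, and $g\in\mathcal O(A^*)$. In the near region, $g_{rr}\in\mathcal O(A/t)$.
- **(A3)** $g_r\in C_tH^1(\mathbb R_+)$, and $g_r-e^{it\partial_r^2}z\to0$ in $H^1(\mathbb R_+)$ for some $z\in H^1(\mathbb R)$.

By (A1) and Lemma 7, for large $t$,
$$q\in\mathcal O(A),\qquad q/p\to1,\qquad t|q'|\le C_0A.\tag{4.1}$$
The error $Lv+N(v)$ equals
$$\mathcal E(q,g)=i\partial_tQ_q+Lg+R(q,g),\qquad R(q,g)=N(Q_q+g)-N(Q_q).$$

A *monomial* means $r^{-4}$ times a product of five factors, some of them conjugated. The term $R$ is a sum of monomials in $Q_q$ and $g$, each containing $g$. In the near region, (2.2) and (A2) give
$$Q_q\in\mathcal O(Ar/\varrho),\qquad g\in\mathcal O(Ay^2)\subset\mathcal O(Ar/\varrho).$$
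Each monomial of $R$ therefore has near-region weight
$$r^{-4}(Ar/\varrho)^4Ay^2\lesssim At^{-1}\ell^2/\varrho^2.\tag{4.2}$$

We also use the following consequence of Gronwall's inequality and $\int_0^\infty r\ell^2\varrho^{-4}dr\le1$. If $h(0)=h_r(0)=0$, then
$$|h_{rr}|\le C\ell^2\varrho^{-4}|h|+f\quad\Longrightarrow\quad\frac{|h|}r+|h_r|\le2e^C\int_0^rf.\tag{4.3}$$

**Lemma 8 (inner correction).** Let $(q,g)$ be admissible and let $\mu\lesssim A$ be tempered. Suppose $\mathcal E(q,g)\in\mathcal O(\mu t^{-1}\ell^2/\varrho^2)$ in the near region. Then there is $H$, supported in $y\le2$, such that $(q,g+H)$ is admissible with the same $z$, and $\mathcal E(q,g+H)\in\mathcal O(\mu\varepsilon/t)$ in the near region.

*Proof.* Write $Q=Q_q$, $\mathcal E=\mathcal E(q,g)$, and $\mathcal Vh=r^{-4}(3|Q|^4h+2|Q|^2Q^2\bar h)$. The coefficients of $\mathcal V$ are bounded by $C\ell^2\varrho^{-4}$ and belong to $\mathcal O(\ell^2\varrho^{-4})$. On $y\le2$, solve the ODE
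$$h_{rr}+\mathcal Vh=-\mathcal E,\qquad h(0,t)=h_r(0,t)=0 .$$
The functions $\Gamma h$ exist by differentiability of solutions with respect to parameters, here scaling and time translation. They have zero Cauchy data and satisfy
$$\partial_r^2\Gamma h=-(S+2)^k\partial_t^j(\mathcal Vh+\mathcal E).$$
Apply (4.3) inductively in $j$ and $k$, using $\int_0^r\ell^2\varrho^{-2}=\ell r/\varrho$. This gives
$$h,\ rh_r,\ r^2h_{rr}\in\mathcal O(\mu y^2\ell/\varrho).\tag{4.4}$$
The induction closes because the lower-order terms have weight $\ell^2\varrho^{-4}\mu y^2\le\mu t^{-1}\ell^2/\varrho^2$. Note that $y^2\ell/\varrho\le\min(y^2,2\varepsilon)$.

Set $H=\chi(y)h$. Then (A2) is preserved. So is (A3), because $\|H_r\|_{H^1}\lesssim t^{\eta-1/4}A\to0$. The new error is
$$(1-\chi)\mathcal E+[\partial_r^2,\chi]h+\frac i{2t}(SH-rH_r)+\big\{N(Q+g+H)-N(Q+g)-\mathcal VH\big\}.$$
The first two terms are supported in $y\ge1$. By the hypothesis and (4.4), the first three terms lie in $\mathcal O(\mu\varepsilon/t)$ in the near region. Each monomial in the braces contains one factor $H$ and a second factor $g$ or $H$. Its weight is at most
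$$r^{-4}(Ar/\varrho)^3\,Ay^2\,\mu\varepsilon\lesssim\mu\varepsilon/t .\qquad∎$$

**Lemma 9 (one full step).** Let $(q,g)$ be admissible with $\mathcal E(q,g)\in\mathcal O(m/t_+)$. Suppose $m$ is of type I or II and $\mu=m(0,\cdot)\lesssim A\varepsilon$. Then there is an admissible pair with error in $\mathcal O(m'/t_+)$, where
$$m'=t^{-\delta}\mu(t)+t_+^{-\delta}m .$$
The change in $z$ can be made arbitrarily small.

*Proof.* Extend $\mathcal E(q,g)$ evenly and solve $Lw=-\mathcal E(q,g)$ by Proposition 6. Put
$$q_1=q+w(0,t),\qquad g_1=g+w-w(0,t).$$
This pair is admissible, and
$$\mathcal E(q_1,g_1)=i\partial_t\big[(Q_{q_1}-q_1)-(Q_q-q)\big]+R(q_1,g_1)-R(q,g).$$
By (2.2), the first term lies in $\mathcal O(\mu t^{-1}\ell^2/\varrho^2)$ everywhere. In the far region this weight is $\lesssim\mu\varepsilon^2/t_+$.

Expand $R(q_1,g_1)-R(q,g)$ by changing one factor at a time. In the near region the increments satisfy
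$$Q_{q_1}-Q_q\in\mathcal O(\mu r/\varrho),\qquad g_1-g\in\mathcal O(\mu y^2).$$
Each weight is $\mu/A$ times that of the factor being replaced. By (4.2), the difference lies in $\mathcal O(\mu t^{-1}\ell^2/\varrho^2)$ there.

In the far region the increments lie in $\mathcal O(m)$ and the other factors in $\mathcal O(A^*)$. The difference has weight $r^{-4}(A^*)^4m\lesssim t_+^{-1-2\delta}m$.

Now apply Lemma 8 to $(q_1,g_1)$ and use $\varepsilon\lesssim t^{-\delta}$. ∎

**Proposition 10.** For every $n$ there is an admissible pair, with $\|z\|_{H^1}$ arbitrarily small, whose error satisfies
$$\mathcal E\in\mathcal O\big((A\varepsilon)^*/t_+\big)\cap\mathcal O\big(t^{-n}/t_+\big).$$
In particular $\mathcal E\in C^1_tL^2(\mathbb R_+)$ and $\|\mathcal E\|_{L^2}+\|\partial_t\mathcal E\|_{L^2}\lesssim t^{-n}$.

*Proof.* The pair $(q_0,w_0-q_0)$ is admissible. Its error is $i\partial_t(Q_{q_0}-q_0)+R$. In the near region this lies in $\mathcal O(At^{-1}\ell^2/\varrho^2)$, by (2.2) and (4.2). In the far region it has weight
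$$\frac{A\varepsilon^2}{t_+}+\frac{(A^*)^5}{t_+^2}\lesssim\frac{(A\varepsilon^2)^*}{t_+},$$
because $A(\sigma)^4/t_+\le9\varepsilon(\sigma)^2$ for $\sigma\le t_+$. Lemma 8 with $\mu=A$ gives a pair with error in $\mathcal O((A\varepsilon)^*/t_+)$.

Fix $J\in\mathbb N$ with $t^{-J}\lesssim A\varepsilon$. For $m=\mu^*$, Lemma 9 gives $m'\lesssim(t^{-\delta}\mu)^*$. After finitely many type I steps we may therefore take $m=(t^{-J})^*=\vartheta^{-J}$.

From then on use $m'\lesssim t^{-\delta}m$. One more type I step gives the type II weight $\vartheta^{-J}t^{-\delta}$. Each type II step gains another factor $t^{-\delta}$, so finitely many steps prove the claim. ∎

## 5. The exact solution

Take the pair from Proposition 10, with $n$ to be chosen. Set $\tilde\lambda=3/|q|^2$ and $\tilde\alpha=\arg q$. By (4.1), $\tilde\lambda/\lambda\to1$, and we choose the argument so that $\tilde\alpha-\alpha\to0$. Write
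$$\Psi=\frac{Q_q+g}r=e^{i\tilde\alpha}\tilde\lambda^{1/2}U(\rho,t),\qquad\rho=\tilde\lambda r .$$
Then $\Psi\in C_tX$ and $\|\Psi\|_X\lesssim t^M$. It is essential below that the constants $C_0$ do not depend on $n$, although $t_0$ does.

### 5.1. The potential

**Lemma 11.** Let $V_1=|U|^4-W^4$ and $V_2=|U|^2U^2-W^4$. For large $t$,
$$\|V_if\|_{H^2(\mathbb R^3)}\le C_0\varepsilon^2\|f\|_{H^2(\mathbb R^3)},\qquad i=1,2.$$

*Proof.* By Hardy's inequality it suffices to prove, for $V=V_1,V_2$,
$$|V|+|V_\rho|+\min(1,\rho)|V_{\rho\rho}|\le C_0\varepsilon^2.\tag{5.1}$$

*Near region.* Put $\phi=U-W$, so that $|(\rho\phi)_{\rho\rho}|=\tilde\lambda^{-3/2}|g_{rr}|$. Suppose $|g_{rr}|\le\Theta A/t$ on $[0,r]$, with $\Theta\ge1$. Integration gives $|\rho^l\partial_\rho^l\phi|\le C_0\Theta\varepsilon^2\rho$ for $l\le2$. Since $\varepsilon^2\rho\le C_0\langle\rho\rangle^{-1}$ here, we get
$$|\rho^l\partial_\rho^lV|\le C_0\Theta^4\varepsilon^2\rho\langle\rho\rangle^{-3}.$$
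The left side of (5.1) is then at most $C_0\Theta^4\varepsilon^2\langle\rho\rangle^{-2}$. By (A2) we may take $\Theta=t^{\delta/4}$, which proves (5.1) for $\rho\ge t^{\delta/2}$.

For $\rho\le t^{\delta/2}$ we have $y\lesssim t^{-\delta/2}$, and we use the identity
$$g_{rr}=\mathcal E-i\partial_tQ_q-ig_t-R(q,g).\tag{5.2}$$
By (4.1), $|\partial_tQ_q|\le C_0A/t$. Since $g\in\mathcal O(Ay^2)$ and $\mathcal E\in\mathcal O(A\varepsilon/t)$, we have $|g_t|+|\mathcal E|=o(A/t)$ and $|g|=o(Ar/\varrho)$, uniformly in this region. In particular $|R|\le C_0\ell^2\varrho^{-4}|g|$. Now (4.3) gives $|g|\le C_0Ar^2/t$, and (5.2) gives $|g_{rr}|\le C_0A/t$. So we may take $\Theta=C_0$.

*Far region.* By (A2) and (5.2),
$$|\partial_r^lg|\lesssim\vartheta^{-l/2}t_+^{1/4-\delta/4}\qquad\text{for }l=0,2.$$
Interpolation on $[r,r+\vartheta^{1/2}]\subset[r,2r]$ gives the case $l=1$. Thus the $l$-th derivatives of $g/r$ and $Q_q/r$ are $O(\vartheta^{-l/2}t_+^{-1/4-\delta/4})$. Since $\ell^2/\vartheta\lesssim t/t_-=t_+/t$, we obtain for $l\le2$
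$$|\partial_\rho^lV|\lesssim\ell^2(\ell^2/\vartheta)^{l/2}t_+^{-1-\delta}\lesssim\varepsilon^2t^{-\delta}.$$
This proves (5.1) for large $t$. ∎

### 5.2. The linearized equation

Regard spaces of radial complex functions as real vector spaces. Set
$$\mathcal Af=i(\Delta f+3W^4f+2W^4\bar f),\qquad\Lambda=\tfrac12+\rho\partial_\rho,\qquad\sigma_3=\operatorname{diag}(1,-1).$$

**Proposition 12 ([OP], building on [DM]).**

(i) The operator $\mathcal A$ has simple eigenvalues $\pm e_0$ with $e_0>0$. Their spectral projections $P_\pm$ have rank one and Schwartz kernels. Put $P=1-P_+-P_-$.

(ii) There is a bounded real-linear map $\Phi:L^2_{\rm rad}(\mathbb R^3)\to L^2(\mathbb R_+,dk;\mathbb C^2)$ such that, for Schwartz $f$,
$$\Phi\mathcal Af=-ik^2\sigma_3\Phi f,\qquad\|\Phi\Lambda f+k\partial_k\Phi f\|_{L^2}\le C\|f\|_{L^2}.$$

(iii) For a suitable $c_1>0$, the quadratic form
$$\mathcal Q(f)=\int\big(|\nabla f|^2-3W^4|f|^2-2W^4\operatorname{Re}(f^2)\big)+c_1\|\Phi f\|_{L^2}^2$$
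is equivalent to $\|f\|_{H^1}^2$ on the range of $P$.

In the notation of [OP], $\Phi f=\mathbb E_\kappa^*\sigma_3(f,\bar f)^{\mathsf T}$ for a fixed small $\kappa$. Part (i) is in §3.1 there. Part (ii) is contained in §4.2 and in the decomposition $Y=Y_0+Y_1$ of §4.3, both consequences of their Lemma 4.5. Part (iii) is their Lemma 4.12. These facts concern only the fixed operator $\mathcal A$ and involve no condition on $\lambda$ or $\alpha$.

Write $\mathcal F(\psi)=|\psi|^4\psi$ and $\|u\|_b=\sup_{t\ge t_0}t^b\|u(t)\|_{H^2}$.

**Proposition 13.** There are $b_0,d>0$, independent of $n$, with the following property. For $b\ge b_0$ and $t_0$ large, the equation
$$iu_t+\Delta u+\mathcal F'(\Psi)u=F$$
has a real-linear solution operator on continuous $H^2_{\rm rad}$-valued functions with $\|u\|_b\lesssim\|F\|_{b+d}$. The bound is uniform as $t_0$ increases.

*Proof.* Put $u=e^{i\tilde\alpha}\tilde\lambda^{1/2}f(\tilde\lambda x,\tau)$, where $d\tau=\tilde\lambda^2dt$. Let
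$$\omega=\frac{d\log t}{d\tau}=\frac1{t\tilde\lambda^2}=(1+o(1))\varepsilon^2\to0 .$$
The equation becomes
$$f_\tau=(\mathcal A+\mathcal D)f+i(3V_1f+2V_2\bar f)+h,\qquad\mathcal D=-\frac{\tilde\lambda'}{\tilde\lambda^3}\Lambda-i\frac{\tilde\alpha'}{\tilde\lambda^2},\tag{5.3}$$
where $h$ is the rescaled source. By (4.1), both coefficients in $\mathcal D$ are bounded by $C_0\omega$.

*The projected flow.* Let $\mathcal U(\tau,\tau')$ be the propagator of $f_\tau=\mathcal Af+P\mathcal Df$ on the range of $P$. It exists and preserves Schwartz functions. Indeed, $P(\mathcal A+\mathcal D)P$ differs from the generator of the rescaled free flow by smooth potentials with bounded derivatives and by finite-rank operators with Schwartz kernels.

We estimate $\mathcal U$ as in [OP, §4.3]. The bilinear form of $\mathcal Q$ satisfies $\mathcal Q(\mathcal Af,f)=0$. Integration by parts in $\rho$ and $k$, together with Proposition 12(ii), gives $|\mathcal Q(\Lambda f,f)|\le C\|f\|_{H^1}^2$. Also $(1-P)\Lambda$ is bounded on $H^1$. Hence
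$$\Big|\frac d{d\tau}\mathcal Q(f)\Big|\le C_0\,\omega\,\mathcal Q(f).$$
The function $\mathcal Af$ solves the same equation with the extra source $P[\mathcal A,\mathcal D]f$. This source has $H^1$ norm at most $C_0\omega\|f\|_{H^3}$. So the same differential inequality holds for $\mathcal Q(f)+\mathcal Q(\mathcal Af)\sim\|f\|_{H^3}^2$. Gronwall's inequality and interpolation give
$$\|\mathcal U(\tau,\tau')P\|_{H^2\to H^2}\le C_0(t'/t)^{C_0},\qquad t'=t(\tau')\ge t.$$

*The full equation.* Define
$$\mathcal Gh(\tau)=-\int_\tau^\infty\big(\mathcal U(\tau,\tau')P+e^{e_0(\tau-\tau')}P_+\big)h(\tau')\,d\tau'+\int_{\tau(t_0)}^\tau e^{-e_0(\tau-\tau')}P_-h(\tau')\,d\tau' .$$
Suppose $\|h\|_{H^2}\le\omega t^{-b}$. Since $\omega\,d\tau=dt/t$, the first integral has norm at most $C_0t^{-b}/(b-C_0)$.

Take $t_0$ so large that $\omega\le e_0/(2b)$. Then $(t/t')^b\le e^{e_0(\tau-\tau')/2}$ for $\tau'\le\tau$. So the second integral has norm at most $C_0t^{-b}/b$. For large $b$ we conclude that
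$$\|\mathcal Gh\|_b\le C_0b^{-1}\|h/\omega\|_b .$$

Equation (5.3) is solved by $f=\mathcal G(\mathcal Bf+h)$, where
$$\mathcal Bf=(1-P)\mathcal Df+P\mathcal D(1-P)f+i(3V_1f+2V_2\bar f).$$
By Lemma 11, $\|\mathcal B\|_{H^2\to H^2}\le C_0\omega$. The Neumann series therefore converges for $b\ge b_0$, with $b_0$ depending only on $M$.

The factor $1/\omega$ and the return to the original variables cost only fixed powers of $t$ and $\tilde\lambda^{\pm1}$. These are $O(t^d)$, with $d$ depending only on $M$. ∎

### 5.3. Proof of Theorems 1 and 2(a)

Fix $b>\max(b_0,d+4M)$, and then take $n=2b$. The error $\mathcal E/r$ of $\Psi$ has been controlled only in $C^1_tL^2(\mathbb R^3)$. To gain regularity, set
$$u_1=(1-\Delta)^{-1}(\mathcal E/r),\qquad\text{so that}\qquad\|u_1\|_{H^2}+\|\partial_tu_1\|_{H^2}\lesssim t^{-2b}.$$
Since $\mathcal E/r+\Delta u_1=u_1$, the function $\psi=\Psi+u_1+u$ solves (1.1) exactly when
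$$iu_t+\Delta u+\mathcal F'(\Psi)u=-\mathcal M(u),$$
where
$$\mathcal M(u)=u_1+i\partial_tu_1+\mathcal F(\Psi+u_1+u)-\mathcal F(\Psi)-\mathcal F'(\Psi)u .$$
Sobolev embedding gives $\|f_1f_2\|_{H^2}\lesssim\|f_1\|_X\|f_2\|_{H^2}$. On the ball $\|u\|_b\le1$ we therefore have
$$\|\mathcal M(u)\|_{b+d}\lesssim t_0^{d+4M-b},\qquad\|\mathcal M(u)-\mathcal M(\tilde u)\|_{b+d}\lesssim t_0^{d+4M-b}\|u-\tilde u\|_b .$$
For large $t_0$, Proposition 13 and the contraction principle give a solution $\psi\in C([t_0,\infty);X)$ with $\|\psi-\Psi\|_{H^2}\lesssim t^{-b}$.

It remains to identify the radiation. With $z$ from (A3), define the even function $z_1$ by $\hat z_1(\xi)=\hat z(|\xi|)$. The difference $z-z_1$ has only negative frequencies. By density and nonstationary phase, $e^{it\partial_r^2}(z-z_1)\to0$ in $H^1(\mathbb R_+)$. Put
$$\zeta^*(r)=\frac1r\int_0^rz_1 .$$
Then $\|\zeta^*\|_X\le C\|z\|_{H^1}\le\eta_0$ if $z$ is small enough. Moreover $\partial_r(re^{it\Delta}\zeta^*)=e^{it\partial_r^2}z_1$. By (A3), $g/r-e^{it\Delta}\zeta^*\to0$ in $X$. Hence
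$$\psi-e^{i\tilde\alpha}W_{\tilde\lambda}-e^{it\Delta}\zeta^*\to0\quad\text{in }X .$$

Finally,
$$\|e^{i\tilde\alpha}W_{\tilde\lambda}-e^{i\alpha}W_\lambda\|_{\dot H^l}\lesssim\lambda^{l-1}|q/p-1|,\qquad l=1,2 .$$
For $l=1$ this tends to $0$ by (4.1), which proves Theorem 1.

For power laws, Lemma 7 and (A1) give $|q/p-1|\lesssim t^\eta\varepsilon$. Since $\lambda\varepsilon=t^{-1/2}$, the $\dot H^2$ norm also tends to $0$. This proves Theorem 2(a). ∎

## 6. Proof of Theorem 2(b)

Let $u=\psi-e^{it\Delta}\zeta^*$. By density and the dispersive estimate, $e^{it\Delta}\zeta^*\to0$ in $L^6$. Since $L^{6/5}\subset\dot H^{-1}$, (1.2) gives
$$iu_t=-\Delta(u-e^{i\alpha}W_\lambda)-\big(|\psi|^4\psi-e^{i\alpha}W_\lambda^5\big)\to0\quad\text{in }\dot H^{-1}.$$

Suppose $t_n\to\infty$ and $t_n\lambda_n^2$ stays bounded, where $\lambda_n=\lambda(t_n)$. Choose a real $\varphi\in C_c^\infty$ with $\int W\varphi=1$, and put $\varphi_n=\lambda_n^{5/2}\varphi(\lambda_n\cdot)$. Then $\|\varphi_n\|_{\dot H^1}=C\lambda_n^2$. Also $\varphi_n\rightharpoonup0$ in $L^{6/5}$, because $\lambda_n\to0$. By (1.2),
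$$1+o(1)=\Big|\int u(t_n)\varphi_n\Big|\le\Big|\int u(t_0)\varphi_n\Big|+C\lambda_n^2\int_{t_0}^{t_n}\|u_t\|_{\dot H^{-1}}dt=o(1)+o(t_n\lambda_n^2).$$
The right side tends to $0$, a contradiction. ∎
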